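\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{Existence and Small Deborah Number Limit for Weak Solutions of the Three-Dimensional Doi-Onsager/Navier-Stokes System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that finite energy weak solutions of the Doi-Onsager equation, coupled to the Navier-Stokes equations on the three-dimensional torus, converge along subsequences to weak solutions of the Ericksen-Leslie system as the Deborah number and the interaction range tend to zero. The result is global in time and needs no smallness, symmetry or smoothness. The limit system contains the full Leslie stress, the elastic force in the form $-(\nabla n)^Th$, and no defect measure. We also construct the weak solutions of the kinetic system. The main new tools are an almost monotonicity formula for the nonlocal energy and solenoidal test fields which vanish where this energy concentrates.
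\end{abstract}

\noindent{\bf AMS-Classification:} Primary: 76A15; Secondary: 35Q35, 35B25, 45K05

\section{Introduction}\label{intro}

The Doi-Onsager model, cf.\ Doi and Edwards~\cite{DE}, describes a nematic liquid crystal through the distribution of the orientations of its rod-like molecules. If the Deborah number is $\eps^2$, the range of the interaction is $\eps$, and translational diffusion is neglected, it leads to the system
\begin{align}
\partial_t f+v\cdot\nabla f+\Div_m\big(fP_m(\nabla v)m\big)&=\eps^{-2}\Div_m(f\nabla_m\mu),\label{eq:DO1}\\
\mu=\log f-\alpha\, m\cdot Km,\qquad K&=k_\eps*Q,\label{eq:DO2}\\
\partial_t v+v\cdot\nabla v-\nu\Delta v+\nabla p&=\Div\sigma+\alpha\eps^{-2}Q:\nabla K,\qquad \Div v=0\label{eq:DO3}
\end{align}
for $(t,x)\in\Omega_T:=(0,T)\times\T$ and $m\in\Sp$, where $\T=\R^3/\mathbb{Z}^3$. Here $f(t,x,\cdot)$ is a probability density on $\Sp$, $\langle\cdot\rangle_f$ is the corresponding mean value, and $Q=Q[f]=\langle m\otimes m-\frac13I\rangle_f$. Moreover, $v$ is the velocity, $(\nabla v)_{ij}=\partial_jv_i$, $P_m=I-m\otimes m$, $k_\eps=\eps^{-3}k(\cdot/\eps)$ is the interaction kernel, and $\alpha,\nu>0$. With the symmetric part $D$ of $\nabla v$ the stress is
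\[
\sigma=\tfrac12\langle(m\cdot Dm)\,m\otimes m\rangle_f+\tau,\qquad \tau=\eps^{-2}\int_{\Sp}f\nabla_m\mu\otimes m\,dm,
\]
and $(\Div\sigma)_i=\partial_j\sigma_{ij}$. Repeated indices are summed. A positive constant in front of $\partial_tv+v\cdot\nabla v$ would not affect any argument below, and we have set it equal to one.

For dilute suspensions, i.e., $\alpha=0$, global weak solutions were constructed by Lions and Masmoudi~\cite{LM}. For variants with translational diffusion we refer to Zhang and Zhang~\cite{ZZ} and Sieber~\cite{Sieber}.

On the macroscopic level the same material is described by a unit vector $n$, the director. The Ericksen-Leslie system, cf.\ \cite{Leslie}, reads
\begin{align}
\partial_t v+v\cdot\nabla v-\nu\Delta v+\nabla p&=\Div\sigma^L-(\nabla n)^Th,\qquad\Div v=0,\label{eq:EL1}\\
\gamma_1N+\gamma_2P_nDn&=h,\label{eq:EL2}\\
h&=2\alpha S^2P_n\,\partial_j(A_{ij}\partial_in).\label{eq:EL3}
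\end{align}
Here $N=\partial_tn+v\cdot\nabla n-(\nabla v-D)n$ is the corotational derivative, $h$ is the tangential molecular field, and
\[
\sigma^L=\alpha_1(n\cdot Dn)n\otimes n+\alpha_2N\otimes n+\alpha_3n\otimes N+\alpha_4D+\alpha_5Dn\otimes n+\alpha_6n\otimes Dn
\]
is the Leslie stress. The coefficients are specified in Section~\ref{sec:prelim}. For smooth $n$ the force $-(\nabla n)^Th$ and the divergence of the Ericksen stress differ by a gradient.

The passage from the first system to the second was carried out formally by Kuzuu and Doi~\cite{KD} for homogeneous flows and by E and Zhang~\cite{EZ} in general. Wang, Zhang, and Zhang~\cite{WZZ} justified it by a Hilbert expansion. Their theorem starts from an $H^{20}$-solution of the limit system whose director avoids a fixed axis. It requires initial data which match the expansion, and it holds only as long as this smooth solution exists. In particular, it does not cover point defects. For weak solutions, Liu and Wang~\cite{LW2} treated the equation without the fluid and obtained the harmonic map heat flow. The static limit was studied by Liu and Wang~\cite{LW1}, Taylor~\cite{Taylor}, and Canevari and Taylor~\cite{CT}.

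Once the fluid is present, the main obstacle is the elastic force, which is a product of two weakly convergent sequences. This difficulty occurs already for local approximations of Ginzburg-Landau type. In two dimensions it was overcome by Kortum~\cite{Kortum}, Du, Huang, and Wang~\cite{DHW}, and Xin and Zhang~\cite{XZ}, who use that the energy concentrates only in points. In three dimensions it can concentrate on curves. Lin and Wang~\cite{LinWang} exclude this by confining the director to a hemisphere, Kortum and Wang~\cite{KW} assume axial symmetry, and Lasarzik~\cite{Lasarzik} keeps a defect measure. We are not aware of a result on the limit $\eps\to0$ for weak solutions of \eqref{eq:DO1}--\eqref{eq:DO3} in three dimensions.

Our aim is to prove such a result. We show in Theorem~\ref{thm:main} that every sequence of weak solutions with bounded initial energy has a subsequence which converges on the whole interval $[0,T]$ to a weak solution of \eqref{eq:EL1}--\eqref{eq:EL3}.

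We start from the method used by Abels and Terasawa~\cite{AT} for the nonlocal Cahn-Hilliard equation, which builds on \cite{BBM,Ponce}. There a bound on the nonlocal energy replaces a compact embedding by means of an inequality of Ehrling type, and the second moments of an anisotropic kernel determine the limit operator. Applied to $Q[f]$, this gives strong compactness and leads to \eqref{eq:EL2}, \eqref{eq:EL3} and the Leslie stress. For the elastic force we add two arguments.

First, we prove that the nonlocal energy satisfies an almost monotonicity formula for all non-negative radial Schwartz kernels and their linear images. It rests on the inequality $3\sin s\le s(2+\cos s)$ for $s\ge0$, and it confines concentration to sets of dimension one.

Secondly, a viscous fluid cannot carry a force on such a set, as in Stokes' paradox. We have no uniform control of the motion of these sets. However, a structure of size $s$ persists for a time of almost $s^{3/2}$, which is much longer than the viscous time $s^2$. This allows us to remove the concentration set scale by scale, before passing to the limit.

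Section~\ref{sec:prelim} contains the assumptions and the notions of solution. In Section~\ref{sec:Existence} we construct weak solutions for fixed $\eps$. The concentration set is estimated in Section~\ref{sec:Conc}. The convergence theorem is stated and proved in Section~\ref{sec:Limit}.

\section{Assumptions and Preliminaries}\label{sec:prelim}

Let $\Sym$ be the space of symmetric traceless $3\times3$ matrices. For $u\in\Sym$ we set
\[
Z(u)=\int_{\Sp}e^{\alpha m\cdot um}\,dm,\qquad \pi_u(m)=\frac{e^{\alpha m\cdot um}}{Z(u)},\qquad \Lambda(u)=Q[\pi_u]=\tfrac1\alpha\nabla\log Z(u),
\]
and $G(u)=\frac\alpha2|u|^2-\log Z(u)-c_\alpha$, where $c_\alpha$ is chosen such that $\min G=0$. We assume:
\begin{enumerate}
\item[(A1)] $k$ is a non-negative Schwartz function with $\int_{\R^3}k\,dz=1$, which becomes radial after an invertible linear change of variables.
\item[(A2)] The isotropic state is not a ground state, i.e., $G(0)>0$.
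\end{enumerate}

\begin{remark}
All centered Gaussian densities satisfy (A1). In contrast to \cite{WZZ}, we impose a sign on $k$ and none on its Fourier transform. Condition (A2) holds for all $\alpha>\frac{15}2$, because $D^2G(0)=\alpha(1-\frac{2\alpha}{15})\operatorname{Id}$.
\end{remark}

Functions on $\T$ are identified with periodic functions on $\R^3$. We write
\[
\delta_zg(x)=\frac{g(x)-g(x-\eps z)}\eps,\qquad \LL_\eps g=\frac{g-k_\eps*g}{\eps^2},\qquad A=\frac12\int_{\R^3}k(z)\,z\otimes z\,dz,
\]
\[
\E_\eps(g)=\frac14\iint k(z)|\delta_zg|^2\,dz\,dx=\frac12\int g\cdot\LL_\eps g\,dx,\qquad \E_0(g)=\frac12\int A_{ij}\partial_ig\cdot\partial_jg\,dx.
\]
The operator $\LL_\eps$ has the symbol $\eps^{-2}\ell(\eps\xi)$, where
\begin{equation}\label{eq:symbol}
\ell(\xi)=\int_{\R^3}k(z)(1-\cos\xi\cdot z)\,dz,\qquad c\min(1,|\xi|^2)\le\ell(\xi)\le C\min(1,|\xi|^2).
\end{equation}
The lower bound holds since $A$ is positive definite, $\ell(\xi)>0$ for $\xi\ne0$, and $\ell\to1$ at infinity. The next lemma is the periodic counterpart of the two lemmas in \cite[Section~2]{AT}; see also \cite{Taylor}.

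\begin{lemma}\label{lem:nonlocal}
\begin{enumerate}
\item[(i)] $\|\delta_zg\|_{L^2}^2\le C(1+|z|)^2\E_\eps(g)$, both on $\T$ and on $\R^3$.
\item[(ii)] For every $\delta>0$ there are $C_\delta,\eps_\delta>0$ such that for $\eps_1,\eps_2<\eps_\delta$
\[
\|g_1-g_2\|_{L^2(\T)}^2\le\delta\big(\E_{\eps_1}(g_1)+\E_{\eps_2}(g_2)\big)+C_\delta\|g_1-g_2\|_{H^{-1}(\T)}^2.
\]
\item[(iii)] If $g_\eps\to g$ in $L^2(\T)$ and $\E_\eps(g_\eps)$ is bounded, then $g\in H^1(\T)$, $\delta_zg_\eps\rightharpoonup z\cdot\nabla g$ in $L^2$ for every $z$, and $\E_0(g)\le\liminf\E_\eps(g_\eps)$. Moreover, $\E_\eps(g)\to\E_0(g)$ for every $g\in H^1(\T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{eq:symbol} and Plancherel's theorem. By \eqref{eq:symbol} the frequencies $|\xi|>R$ contribute at most $C(R^{-2}+\eps^2)\E_\eps(g)$ to $\|g\|_{L^2}^2$, which gives (ii). In (iii), $\delta_zg_\eps$ is bounded in $L^2$ by (i) and converges in distributions. The remaining claims follow from Fatou's lemma and dominated convergence with respect to $z$.
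\end{proof}

The local free energy of a probability density $f$ on $\Sp$ is
\begin{equation}\label{eq:F}
\mathcal F(f)=\int_{\Sp}f\log f\,dm-\frac\alpha2|Q[f]|^2-c_\alpha=\int_{\Sp}f\log\frac f{\pi_{Q[f]}}\,dm+G(Q[f]).
\end{equation}
We put $\NN=\{G=0\}$ and
\[
W(u)=\mathcal F(\pi_u)=\alpha u:\Lambda(u)-\log Z(u)-\tfrac\alpha2|\Lambda(u)|^2-c_\alpha.
\]
We use the theorem of Liu, Zhang, and Zhang~\cite{LZZ} and Fatkullin and Slastikov~\cite{FS} that every solution of $u=\Lambda(u)$ is a real multiple of $n\otimes n-\frac13I$ for some $n\in\Sp$. The following non-degeneracy is known, cf.\ \cite{WZZ}. We include a short proof.

\begin{lemma}\label{lem:bulk}
There is some $S>0$ with $\NN=\{S(n\otimes n-\frac13I):n\in\Sp\}$. Furthermore, there is some $\theta<1$ such that for $|u|\le1$ and $d=\dist(u,\NN)$
\begin{gather*}
G(u)\ge cd^2,\qquad cd^2\le W(u)\le Cd^2,\\
\dist(\Lambda(u),\NN)\le\theta d+Cd^2,\qquad c\le D\Lambda(u)\le1+Cd.
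\end{gather*}
\end{lemma}
\begin{proof}
The operator $D\Lambda(u)$ is $\alpha$ times the covariance of $m\otimes m$ under $\pi_u$. Hence it is symmetric and positive definite. Let $u=S(n\otimes n-\frac13I)\in\NN$. Then $\eta:=\alpha S\ne0$ by (A2), and $D\Lambda(u)\le1$ by minimality.

Put $y=(m\cdot n)^2$ and $b(\eta)=\langle y(1-y)\rangle$, where means are taken with the weight $e^{\eta y}$. An integration by parts gives $\frac12\langle3y-1\rangle=\eta b(\eta)$, so that $u=\Lambda(u)$ means $\alpha b(\eta)=1$. By symmetry, $D\Lambda(u)$ is a multiple of the identity on the tangent space of the orbit of $u$, on $\{u'\in\Sym:u'n=0\}$, and on $\R u$. The three eigenvalues are
\[
\alpha b=1,\qquad \tfrac\alpha4\langle(1-y)^2\rangle=1-\tfrac{\alpha\eta}2\langle y(1-y)^2\rangle,\qquad 1+\alpha\eta b'(\eta).
\]
For the second one we have integrated by parts, using $(t(1-t^2)^2)'=(1-t^2)(1-5t^2)$. Thus $\eta>0$, the second eigenvalue is less than one, and $b'(\eta)\le0$.

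At any zero of $b'$ the function $y(1-y)-b$ is orthogonal to $1$ and $y$. Therefore
\[
b''=\langle(y(1-y)-b)y^2\rangle=-\langle(y(1-y)-b)^2\rangle<0
\]
there. The derivative of $G$ along $\R u$ is a positive multiple of $\eta(1-\alpha b(\eta))$, and it would not change sign if $b'(\eta)=0$. Hence $b'(\eta)<0$. Since $b$ has at most one critical point, this determines $\eta$.

So $D\Lambda\le\theta<1$ on the normal spaces of $\NN$. Taylor's formula and compactness give the estimates for $G$ and $\Lambda$. Finally, $W$ is smooth, vanishes on $\NN$, and satisfies $W\ge G\circ\Lambda$, while $\Lambda$ is bi-Lipschitz on the unit ball and fixes $\NN$.
\end{proof}

The total energy is
\[
E_\eps(v,f)=\frac12\|v\|_{L^2}^2+\alpha\E_\eps(Q[f])+\eps^{-2}\int_{\T}\mathcal F(f)\,dx.
\]

\begin{definition}\label{def:DO}
A pair $(v,f)$ is a weak solution of \eqref{eq:DO1}--\eqref{eq:DO3} if the following holds.
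\begin{enumerate}
\item $v\in C_w([0,T];L^2)\cap L^2(0,T;H^1)$ is solenoidal, $f\in C_w([0,T];L^1(\T\times\Sp))$, $f(t,x,\cdot)$ is a probability density, and $\sqrt f\in L^2(\Omega_T;H^1(\Sp))$.
\item The equations hold in distributions, with $f\nabla_m\mu=\nabla_mf-2\alpha fP_mKm$ and with solenoidal test fields in \eqref{eq:DO3}.
\item With $\phi=2\eps^{-2}(\sqrt{f/\pi_K}-1)$ we have for all $t\in[0,T]$
\begin{multline}\label{eq:energy}
E_\eps(v(t),f(t))+\int_0^t\!\!\int_{\T}\Big(\nu|\nabla v|^2+\tfrac12\langle(m\cdot Dm)^2\rangle_f+\int_{\Sp}\pi_K|\nabla_m\phi|^2\,dm\Big)\,dx\,dt'\\
\le E_\eps(v(0),f(0)).
\end{multline}
\end{enumerate}
\end{definition}
Note that $\pi_K|\nabla_m\phi|^2=\eps^{-4}f|\nabla_m\mu|^2$ is the usual dissipation.

Next we define the coefficients of the limit system. Let $u=S(n\otimes n-\frac13I)$. For $a\perp n$ let $\zeta_a(m)=(m\cdot n)a-(m\cdot a)n$. For antisymmetric $B$ and symmetric $B'$ one computes
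\begin{equation}\label{eq:rot}
\begin{gathered}
\Div_m(\pi_u\zeta_a)=-2\alpha S(m\cdot n)(m\cdot a)\pi_u,\qquad \Div_m(\pi_uBm)=\Div_m(\pi_u\zeta_{Bn}),\\
\langle\zeta_a\cdot B'm\rangle_{\pi_u}=S\,a\cdot B'n.
\end{gathered}
\end{equation}
Let $\phi^a\in H^1(\Sp)$ solve $\Div_m(\pi_u\nabla_m\phi^a)=\Div_m(\pi_u\zeta_a)$. By rotational symmetry there is a constant $\gamma_1>0$ with $\langle\nabla_m\phi^a\cdot\nabla_m\phi^{a'}\rangle_{\pi_u}=\gamma_1a\cdot a'$. Let $S_4$ be the mean of the fourth Legendre polynomial of $m\cdot n$ under $\pi_u$. As in \cite{KD,WZZ} we set $\gamma_2=-S$ and
\begin{gather*}
\alpha_1=-\tfrac12S_4,\qquad\alpha_2=-\tfrac12(S+\gamma_1),\qquad\alpha_3=-\tfrac12(S-\gamma_1),\\
\alpha_4=\tfrac4{15}-\tfrac5{21}S-\tfrac1{35}S_4,\qquad\alpha_5=\tfrac17S_4+\tfrac67S,\qquad\alpha_6=\tfrac17S_4-\tfrac17S.
\end{gather*}

A map $Q$ with values in $\NN$ determines $n$ only up to its sign. We choose any measurable $n$ and put $\partial_in=S^{-1}(\partial_iQ)n$, and likewise for $\partial_t$. The following definition does not depend on this choice.

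\begin{definition}\label{def:EL}
A pair $(v,Q)$ is a weak solution of \eqref{eq:EL1}--\eqref{eq:EL3} if the following holds.
\begin{enumerate}
\item $v\in C_w([0,T];L^2)\cap L^2(0,T;H^1)$ is solenoidal, $Q\in C([0,T];L^2)\cap L^\infty(0,T;H^1)$ has values in $\NN$, and $\partial_tQ+v\cdot\nabla Q\in L^2(\Omega_T)$.
\item The field $h\in L^2(\Omega_T)^3$ given by \eqref{eq:EL2} satisfies
\begin{equation}\label{eq:weakh}
\int_{\Omega_T}h\cdot Bn=-2\alpha S^2\int_{\Omega_T}A_{ij}\,\partial_in\cdot(\partial_jB)n
\end{equation}
for all antisymmetric $B\in C_0^\infty(\Omega_T)^{3\times3}$.
\item Equation \eqref{eq:EL1} holds when tested with solenoidal fields in $C_0^\infty(\Omega_T)^3$.
\end{enumerate}
\end{definition}

\section{Existence of Solutions}\label{sec:Existence}

\begin{theorem}\label{thm:existence}
Let $\eps,T>0$, let $v_0\in L^2(\T)^3$ be solenoidal, and let $f_0(x,\cdot)$ be probability densities with $E_\eps(v_0,f_0)<\infty$. Then \eqref{eq:DO1}--\eqref{eq:DO3} has a weak solution with initial value $(v_0,f_0)$.
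\end{theorem}

The proof uses the propagation of compactness of Lions and Masmoudi~\cite{LM}. As in \cite{CFTZ}, we measure $f$ in a negative Sobolev norm on the sphere.

\begin{proof}
The value of $\eps$ plays no role, and we write the proof for $\eps=1$. An integration by parts shows $\tau=3Q-2\alpha\langle P_mKm\otimes m\rangle_f$. Hence $\sigma$ involves only $K$, $\nabla v$ and moments of $f$ of order at most four.

\emph{Step 1: Approximation.} Let $J_\lambda$ be the Fourier multiplier with symbol $\rho(\lambda\xi)$, where $\rho\in C_0^\infty(\R^3)$ is even, $0\le\rho\le1$, and $\rho(0)=1$. Let $\mathbb P$ be the Helmholtz projection. We solve
\[
\partial_tv_\lambda-\nu\Delta v_\lambda=J_\lambda\mathbb P\big(\Div(\sigma_\lambda-u_\lambda\otimes u_\lambda)+\alpha Q_\lambda:\nabla K_\lambda\big),\qquad v_\lambda(0)=J_\lambda v_0,
\]
together with \eqref{eq:DO1}--\eqref{eq:DO2}, where $u_\lambda=J_\lambda v_\lambda$ replaces $v$ in \eqref{eq:DO1} and in $\sigma_\lambda$. The initial value of $f_\lambda$ is obtained from $f_0$ by the heat flow on $\T\times\Sp$ at time $\lambda$, which does not increase $\iint f\log f$.

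The equation for $v_\lambda$ is finite-dimensional. For given $u_\lambda$ and $K_\lambda$, equation \eqref{eq:DO1} is a linear parabolic equation on $\Sp$ along each trajectory of $u_\lambda$. So the contraction principle gives a local smooth solution with $f_\lambda>0$. Testing with $v_\lambda$ and $\mu_\lambda$ gives \eqref{eq:energy} with equality, where $D$ is formed from $u_\lambda$. Hence the solution is global.

By the theorems of Aubin-Lions, Dunford-Pettis and Arzel\`a-Ascoli we have, for a subsequence $\lambda\to0$,
\begin{gather*}
v_\lambda,u_\lambda\to v\quad\text{in }L^3(\Omega_T),\text{ in }C_w([0,T];L^2),\text{ and weakly in }L^2(0,T;H^1),\\
f_\lambda\to f\ \text{ in }C_w([0,T];L^1),\qquad K_\lambda\to K\ \text{ in }C([0,T];C^1),\qquad\sigma_\lambda\rightharpoonup\ol\sigma\ \text{ in }L^2(\Omega_T).
\end{gather*}
Thus \eqref{eq:DO3} holds with $\ol\sigma$ in place of $\sigma$. In the following, bars denote weak limits along further subsequences, and $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $H^{-4}(\Sp)$. Probability densities are bounded in $H^{-2}(\Sp)$. Hence $\omega:=\ol{\|f_\lambda-f\|^2}$ belongs to $L^\infty(\Omega_T)$. We show that $\omega=0$.

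\emph{Step 2: Oscillations of the velocity gradient.} By truncation at suitable heights, cf.\ \cite{FMP}, we can write $\sigma_\lambda-\ol\sigma=a_\lambda+b_\lambda$, where $|a_\lambda|^2$ is equi-integrable and $b_\lambda\to0$ in $L^{3/2}(\Omega_T)$. Let
\[
\partial_tz_\lambda-\nu\Delta z_\lambda=\mathbb P\Div J_\lambda a_\lambda,\qquad z_\lambda(0)=0,\qquad\Gamma_\lambda=\nabla J_\lambda z_\lambda.
\]
By maximal regularity the map $a_\lambda\mapsto\Gamma_\lambda$ is bounded on $L^p(\Omega_T)$ for $1<p<\infty$, uniformly in $\lambda$. Using $p=2$ and $p=4$ we see that $|\Gamma_\lambda|^2$ is equi-integrable. The right-hand side of the equation for $v_\lambda-v-z_\lambda$ tends to zero in $L^{3/2}(0,T;W^{-1,3/2})$, and its initial value tends to zero in $L^2$. Therefore
\begin{equation}\label{eq:Gamma}
\nabla u_\lambda-\nabla v-\Gamma_\lambda\to0\quad\text{in }L^{3/2}(\Omega_T).
\end{equation}
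Moreover, $\Gamma_\lambda\rightharpoonup0$ and $z_\lambda\to0$ in $L^2(\Omega_T)$, and the pressure belonging to $z_\lambda$ is bounded in $L^2(\Omega_T)$. We test with $\chi^2z_\lambda$, where $\chi\in C_0^\infty(\Omega_T)$. Since the commutator of $J_\lambda$ and $\chi$ has norm $O(\lambda)$ on $L^2$, we obtain $\nu\ol{|\Gamma_\lambda|^2}\le-\ol{a_\lambda:\Gamma_\lambda}$.

Let $\sigma$ be the stress formed from $v$ and $f$. By \eqref{eq:Gamma} and Vitali's theorem,
\[
a_\lambda=\tfrac12\langle(m\cdot\Gamma_\lambda m)m\otimes m\rangle_{f_\lambda}+(\sigma-\ol\sigma)+O\big((1+|\nabla v|)\|f_\lambda-f\|\big)
\]
up to a null sequence in $L^2(\Omega_T)$. The first term has a non-negative product with $\Gamma_\lambda$, and the second does not depend on $\lambda$. Thus
\begin{equation}\label{eq:defect}
\ol{|\Gamma_\lambda|^2}\le C(1+|\nabla v|^2)\,\omega.
\end{equation}

\emph{Step 3: Oscillations of the density.} Put $\mathcal A(\Gamma)g=-\Div_m(gP_m\Gamma m)$. This operator maps $H^{-s}(\Sp)$ to $H^{-s-1}(\Sp)$ with norm at most $C_s|\Gamma|$. We have
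\[
\partial_tf_\lambda+u_\lambda\cdot\nabla f_\lambda=R_\lambda:=\Delta_mf_\lambda+\mathcal A(\nabla u_\lambda+2\alpha K_\lambda)f_\lambda,
\]
and $R_\lambda$ is bounded in $L^2(\Omega_T;H^{-4}(\Sp))$. We pass to the limit in the equation for $\|f_\lambda\|^2$ and subtract the equation for $\|f\|^2$. The latter holds because bounded solutions of transport equations with a solenoidal field in $L^2(0,T;H^1)$ are renormalized, cf.\ DiPerna and Lions~\cite{DL}; we apply this to each coefficient of $f$ with respect to spherical harmonics. We get
\[
\partial_t\omega+\Div(v\omega)=2\ol{(R_\lambda,f_\lambda-f)}\in L^2(\Omega_T),\qquad\omega|_{t=0}=0.
\]
Since $(\Delta_mg,g)=\|g\|^2-\|g\|_{H^{-3}}^2$ and $|(\mathcal A(\Gamma)g,g)|\le C|\Gamma|\|g\|\|g\|_{H^{-3}}$, we have
\[
(\Delta_mg+\mathcal A(\Gamma)g,g)\le C(1+|\Gamma|^2)\|g\|^2.
\]
We use this with $g=f_\lambda-f$ and $\Gamma=\nabla v+2\alpha K$. Together with \eqref{eq:Gamma} and \eqref{eq:defect} it yields
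\[
\ol{(R_\lambda,f_\lambda-f)}\le C(1+|\nabla v|^2)\omega+C\,\ol{|\Gamma_\lambda|\|f_\lambda-f\|}\le C(1+|\nabla v|^2)\omega.
\]
Renormalizing once more, we find $\int_{\T}\log(1+\omega(t)/\delta)\,dx\le C\int_{\Omega_T}(1+|\nabla v|^2)$ for all $\delta>0$. Hence $\omega=0$.

Consequently all moments of $f_\lambda$ converge strongly in $L^2(\Omega_T)$. So $\ol\sigma=\sigma$, and \eqref{eq:DO1} holds. Inequality \eqref{eq:energy} follows from the weak lower semicontinuity of the quadratic terms, the entropy and the Fisher information.
\end{proof}

\section{Concentration of the Nonlocal Energy}\label{sec:Conc}

Time plays no role in this section. Let $\eps\in(0,1)$ and let $Q\colon\T\to\Sym$ be measurable with $|Q|\le1$. We set
\begin{equation}\label{eq:notation}
\begin{gathered}
K=k_\eps*Q,\qquad q=\Lambda(K),\qquad H=\eps^{-2}(Q-q),\\
d=\dist(K,\NN),\qquad e=|\nabla K|^2+\eps^{-2}d^2,\qquad g_s=\nabla(k_s-k_{2s})*Q,
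\end{gathered}
\end{equation}
and assume that
\begin{equation}\label{eq:M}
\int_{\T}(e+|H|^2)\,dx\le M.
\end{equation}
The function $g_s$ is the part of $\nabla K$ at scale $s$. All constants in this section depend only on $M$, $\alpha$ and $k$.

We call $\Sigma\subseteq\T$ \emph{$(C_0,R)$-thin} if, for all $R\le\rho\le r\le1$, its intersection with any ball of radius $r$ can be covered by at most $C_0r/\rho$ balls of radius $\rho$. We fix $\beta=\frac1{200}$.

\begin{theorem}\label{thm:thin}
There are $C_0,\bar s>0$ such that $\|g_s\|_{L^1(\T)}\le C_0s$ for all $s\in[\eps,1]$, and such that for every $s'\in[\eps,\bar s]$ the set
\[
\Sigma(s')=\big\{x\in\T:|g_s(x)|\ge\tfrac12s^{\beta-1}\text{ for some }s\in[\eps,s']\big\}
\]
is $(C_0,(s')^{0.96})$-thin.
\end{theorem}

The proof needs four lemmas. Let $w(x)=(1+|x|^2)^{-3}$, $w_r=r^{-3}w(\cdot/r)$, and
\[
\Theta(x,r)=r^2(w_r*e)(x)=\frac1r\int_{\R^3}w\Big(\frac{x-y}r\Big)e(y)\,dy.
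\]
We use the elementary bounds $w(x+y)\le(1+|y|)^6w(x)$ and, for $s\le r$,
\[
w_s*w_r\le Cw_r,\qquad\Theta(x,s)\le\tfrac rs\Theta(x,r).
\]
The functions $K$ and $q$ are smooth, and $|\nabla q|\le C|\nabla K|$. Hence
\begin{equation}\label{eq:diff}
\frac1r\int_{\R^3}w(x/r)|\delta_zq|^2\,dx\le C(1+|z|)^8\Theta(0,r)\qquad\text{for }r\ge\eps.
\end{equation}
Moreover, $Q=q+\eps^2H$ gives
\begin{equation}\label{eq:GL}
\LL_\eps q=\eps^{-2}(q-K)+k_\eps*H,\qquad \nabla K=-\int_{\R^3}\nabla k(z)\,\delta_zq\,dz+\eps^2\nabla k_\eps*H.
\end{equation}
A linear change of variables alters only the constants in the four lemmas, and their proofs do not use the shape of the period lattice. Therefore we prove them for radial $k$.

The first lemma is an inequality of G\aa rding type.

\begin{lemma}\label{lem:garding}
Let $\kappa(y,z)$ satisfy $|\kappa|+|\nabla_y\kappa|\le Cw(y)(1+|z|)^{-20}$ and
\[
\int_{\R^3}\kappa(y,z)(1-\cos\xi\cdot z)\,dz\ge0\qquad\text{for all }y,\xi\in\R^3.
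\]
Then for $\eps\le r\le1$
\[
\frac1r\iint\kappa(x/r,z)|\delta_zq|^2\,dz\,dx\ge-C(\eps/r)^{1/3}\Theta(0,r).
\]
\end{lemma}
\begin{proof}
Arguing for each component, we may assume that $q$ is scalar. Let $\varrho=\eps^{1/3}r^{2/3}$ and $\chi_a=\chi((\cdot-a)/\varrho)$, where $\chi\in C_0^\infty(B_1)$ and $\int\chi^2=1$. We insert $1=\varrho^{-3}\int\chi_a(x)^2\,da$ and replace $\kappa(x/r,z)$ by $\kappa(a/r,z)$. By \eqref{eq:diff} the error is at most $C(\varrho/r)\Theta(0,r)$.

Now fix $a$, and let $\kappa_a=\kappa(a/r,\cdot)/w(a/r)$ and $V=\chi_a\nabla q$. We replace $\chi_a\delta_zq$ by $\int_0^1z\cdot V(x-t\eps z)\,dt$. The difference is supported in $B_{\varrho(1+|z|)}(a)$ and is bounded by $C\eps\varrho^{-1}|z|^2\int_0^1|\nabla q(x-t\eps z)|\,dt$. Hence Plancherel's theorem gives
\[
\iint\kappa_a\chi_a^2|\delta_zq|^2\,dz\,dx\ge\int\mathsf P(\eps\xi)\hat V\cdot\ol{\hat V}\,d\xi-C\frac\eps\varrho\varrho^3(w_\varrho*e)(a),
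\]
where
\[
\mathsf P(\xi)=\int\kappa_a(z)\,\frac{2(1-\cos\xi\cdot z)}{(\xi\cdot z)^2}\,z\otimes z\,dz.
\]
The matrix $\mathsf P$ is bounded and Lipschitz continuous, and $\mathsf P(\xi)\xi\cdot\xi\ge0$. In particular $\mathsf P(0)\ge0$. For $b\in\mathbb C^3$ we either compare with $\mathsf P(0)$ or split $b$ into its parts parallel and orthogonal to $\xi$. This gives
\[
\mathsf P(\xi)b\cdot\bar b\ge-C\min\Big(|\xi||b|^2,\frac{|b||\xi\times b|}{|\xi|}\Big)\ge-C|b|^{3/2}|\xi\times b|^{1/2}.
\]
Since $\operatorname{curl}V=\nabla\chi_a\times\nabla q$, the integral over $\xi$ is at least
\[
-C\|V\|_{L^2}^{3/2}\|\eps\operatorname{curl}V\|_{L^2}^{1/2}\ge-C(\eps/\varrho)^{1/2}\varrho^3(w_\varrho*e)(a).
\]
We multiply by $r^{-1}\varrho^{-3}w(a/r)$ and integrate over $a$. The claim follows because $(\eps/\varrho)^{1/2}=\varrho/r=(\eps/r)^{1/3}$.
\end{proof}

The next lemma is a nonlocal analogue of the monotonicity formula for stationary harmonic maps, cf.\ Price~\cite{Price}.

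\begin{lemma}\label{lem:mono}
For $\eps\le s\le r\le1$ and all $x$ we have $\Theta(x,s)\le C(\Theta(x,r)+r^{1/2})$. In particular, $\Theta(x,s)\le C$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:cusa}
\xi\cdot\nabla\ell(\xi)\le2\ell(\xi).
\end{equation}
Since $k$ is radial, $\ell(\xi)=\int k(z)\ell_1(|\xi||z|)\,dz$ with $\ell_1(s)=1-\frac{\sin s}s$. The inequality $s\ell_1'\le2\ell_1$ is equivalent to the Cusa-Huygens inequality $3\sin s\le s(2+\cos s)$. The latter holds for all $s\ge0$, because
\[
\frac d{ds}\Big(s-\frac{3\sin s}{2+\cos s}\Big)=\frac{(1-\cos s)^2}{(2+\cos s)^2}.
\]
Let $\mathsf k(z)=2k(z)I+\nabla k(z)\otimes z$. For symmetric $\Gamma\ge0$ we integrate by parts and use \eqref{eq:cusa}. As $\nabla\ell(\xi)$ is parallel to $\xi$, we find
\begin{equation}\label{eq:possym}
\int(\mathsf k:\Gamma)(1-\cos\xi\cdot z)\,dz=\ell\tr\Gamma-\xi\cdot\Gamma\nabla\ell\ge\ell(\xi)\Big(\tr\Gamma-2\frac{\xi\cdot\Gamma\xi}{|\xi|^2}\Big).
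\end{equation}

We may take the center to be the origin and write $\Theta=\Theta(0,r)$. Define
\[
\mathcal T=\frac\alpha4\int\mathsf k(z)|\delta_zq|^2\,dz+\eps^{-2}W(K)I,\qquad\Xi(r)=\frac1r\int_{\R^3}w(x/r)\tr\mathcal T\,dx.
\]
Then $|\Xi|\le C\Theta$. By \eqref{eq:possym} with $\Gamma=I$ and by \eqref{eq:symbol}, Lemma~\ref{lem:garding} applies to $\kappa=w(y)(\tr\mathsf k-c|\nabla k|)$ if $c>0$ is small. Moreover, \eqref{eq:GL} gives
\[
|\nabla K|^2\le C\int|\nabla k||\delta_zq|^2\,dz+2|\eps^2\nabla k_\eps*H|^2,
\]
and $W(K)\ge cd^2$. Thus $\Xi\ge c\Theta-C(\eps/r)^{1/3}\Theta-C\eps^2/r$. Hence there is some $C_1$ such that
\begin{equation}\label{eq:compare}
c\Theta-Cr\le\Xi(r)\le C\Theta\qquad\text{for }C_1\eps\le r\le1.
\end{equation}

Next let $X(x)=r^{-1}w(x/r)x$. We multiply the first equation in \eqref{eq:GL} by $\alpha X\cdot\nabla q$ and use $\nabla(W(K))=\alpha(K-q):\nabla q$ together with
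\[
\int\LL_\eps q:(X\cdot\nabla q)\,dx=\frac1{4\eps^2}\iint k_\eps(x-y)\big(X(x)\cdot\nabla_x+X(y)\cdot\nabla_y\big)|q(x)-q(y)|^2\,dy\,dx.
\]
After integrating by parts we obtain
\begin{multline*}
\frac\alpha4\iint\Big(k(z)\big(\Div X(x)+\Div X(x-\eps z)\big)+\nabla k(z)\cdot\delta_zX\Big)|\delta_zq|^2\,dz\,dx\\
+\eps^{-2}\int W(K)\Div X\,dx=-\alpha\int(k_\eps*H):(X\cdot\nabla q)\,dx.
\end{multline*}
Since $|\nabla^2X|\le Cr^{-2}w(x/r)$, the left-hand side differs from $\int\mathcal T:\nabla X\,dx$ by at most $C(\eps/r)\Theta$. The right-hand side is bounded by $C(r\Theta)^{1/2}$, because $\int_{\R^3}|x/r|^2w(x/r)|k_\eps*H|^2\,dx\le C$.

A direct computation shows
\[
r\Xi'(r)+\int\mathcal T:\nabla X\,dx=\frac1r\int\mathcal T:\Gamma(x/r)\,dx,\qquad\Gamma(y)=6\,\frac{|y|^2I-y\otimes y}{(1+|y|^2)^4}.
\]
Here $0\le\Gamma\le\frac12(\tr\Gamma)I$. So \eqref{eq:possym} allows us to apply Lemma~\ref{lem:garding} to $\kappa=\mathsf k(z):\Gamma(y)$. Since $W\ge0$, we arrive at
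\[
r\Xi'(r)\ge-C(\eps/r)^{1/3}\Theta-C(r\Theta)^{1/2}.
\]
By \eqref{eq:compare}, for large $C_2$ the function $Y=\Xi+C_2r^{1/2}$ is comparable to $\Theta+r^{1/2}$ on $[C_1\eps,1]$, and
\[
rY'\ge-C\big((\eps/r)^{1/3}+r^{1/4}\big)Y.
\]
The integral of the coefficient with respect to $dr/r$ is bounded independently of $\eps$. Hence $Y(s)\le CY(r)$ for $C_1\eps\le s\le r\le1$. Radii between $\eps$ and $C_1\eps$ are covered by $\Theta(x,s)\le\frac{s'}s\Theta(x,s')$ for $s\le s'$.
\end{proof}

We continue with a small energy estimate in the spirit of Chen and Struwe~\cite{CS}. For minimizers of nonlocal energies a related estimate was proved in \cite{CT}.

\begin{lemma}\label{lem:small}
There are $\delta_0,r_0>0$ such that $\eps\le s\le R\le r_0$ and $\Theta(x_0,R)\le\delta_0$ imply $s|g_s(x_0)|\le C(s/R)^{1/4}$.
\end{lemma}
\begin{proof}
We first prove
\begin{equation}\label{eq:L4}
\|\nabla K\|_{L^4(B_{R/2}(x_0))}\le CR^{-1/4}.
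\end{equation}
We rescale so that $x_0=0$ and $R=1$, which replaces $\eps$ by $\eps/R\le1$. By Lemma~\ref{lem:mono} and \eqref{eq:M}, the integral of $e+|H|^2$ over any unit ball is then at most $C$. Furthermore, $\Theta(y,s)\le C(\delta_0+r_0^{1/2})$ for $y\in B_2$ and $\eps\le s\le1$. The function $\eps|\nabla K|+d$ is bounded and has Lipschitz constant $C/\eps$. Hence it is at most $C\Theta(\cdot,\eps)^{1/5}$. Given $\delta\in(0,1)$, we can therefore choose $\delta_0$ and $r_0$ so that
\begin{equation}\label{eq:morrey}
d(y)\le\delta,\qquad\frac s{|B_s|}\int_{B_s(y)}|\nabla K|\,dx\le\delta\qquad\text{for all }y\in B_1,\ 0<s\le1.
\end{equation}

Fix $\chi\in C_0^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Put $\mathsf X=1+\E_\eps(\chi^2\nabla q)^{1/2}$, where the energy is taken over $\R^3$. This number is finite. Lemma~\ref{lem:nonlocal}(i) and the product rule for differences give
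\begin{equation}\label{eq:star}
\|\chi^2\delta_z\nabla q\|_{L^2}+\|\delta_z(\chi^4\nabla q)\|_{L^2}\le C(1+|z|)\mathsf X.
\end{equation}
We derive three estimates from this.

(a) Differentiating the second identity in \eqref{eq:GL} yields $\|\chi^2\nabla^2K\|_{L^2}\le C\mathsf X$. Let $F$ be the Hardy-Littlewood maximal function of $\chi^2|\nabla^2K|$. We argue as Hedberg~\cite{Hedberg}. For $s=t\chi(x)$ with $0<t\le(2\|\nabla\chi\|_\infty)^{-1}$ we have $\chi\ge\chi(x)/2$ on $B_s(x)$. Comparing $\nabla K(x)$ with its mean over this ball, we get $\chi|\nabla K|\le\delta/t+CtF$ from \eqref{eq:morrey}. Optimizing in $t$ gives $\chi^2|\nabla K|^2\le C\delta(F+1)$, and thus
\[
\|\chi\nabla K\|_{L^4}^2\le C\delta\mathsf X.
\]

(b) Since $k$ is even, $\LL_\eps q=-\int\!\int_0^1k(z)\,z\cdot\delta_{tz}\nabla q\,dt\,dz$. So $\|\chi^2\LL_\eps q\|_{L^2}\le C\mathsf X$. For small $\delta$, Lemma~\ref{lem:bulk} gives $|q-K|\ge d-\dist(q,\NN)\ge cd$ on $B_1$. Hence \eqref{eq:GL} implies
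\[
\eps^{-2}\|\chi^2d\|_{L^2}\le C\mathsf X.
\]

(c) We apply $\partial_i$ to the first equation in \eqref{eq:GL} and test with $\chi^4\partial_iq$. The left-hand side becomes
\[
2\E_\eps(\chi^2\nabla q)-\frac12\iint k(z)|\delta_z\chi^2|^2\,\partial_iq(x):\partial_iq(x-\eps z)\,dz\,dx\ge\mathsf X^2-C.
\]
On the right-hand side, $\partial_iq=D\Lambda(K)\partial_iK$ and $0\le D\Lambda(K)\le1+Cd$ give
\[
(\partial_iq-\partial_iK):\partial_iq\le Cd|\nabla K|^2.
\]
In the last term we write $\partial_ik_\eps*H=-\int\partial_ik\,\delta_zH\,dz$ and move the difference to $\chi^4\partial_iq$. By \eqref{eq:star} this term is at most $C\mathsf X$. Altogether,
\[
\mathsf X^2\le C\eps^{-2}\|\chi^2d\|_{L^2}\|\chi\nabla K\|_{L^4}^2+C\mathsf X\le C\delta\mathsf X^2+C\mathsf X.
\]
For small $\delta$ we conclude that $\mathsf X\le C$, and (a) gives \eqref{eq:L4}.

We return to the original variables. From $Q=q+\eps^2H$ we get
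\[
s|g_s(x_0)|\le Cs\,(w_s*|\nabla K|)(x_0)+C\eps^2(w_s*|H|)(x_0).
\]
The last term is at most $C\eps^2s^{-3/2}\le Cs^{1/2}$. In the first term the ball $B_{R/2}(x_0)$ contributes at most $C(s/R)^{1/4}$, by \eqref{eq:L4}. Outside $B_{R/2}$ we have $w_s\le C(s/R)^3w_R$. So the rest is at most $C(s/R)^4\Theta(x_0,R)^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:L1}
We have $\|\LL_\eps Q\|_{L^1(\T)}\le C$, and $\|g_s\|_{L^1(\T)}\le Cs$ for $\eps\le s\le1$.
\end{lemma}
\begin{proof}
Using the nearest point projection onto $\NN$ and a cut-off, we find some $\mathsf N\in C_0^\infty(\Sym;\Sym)$ with $|\mathsf N(u)|\le\dist(u,\NN)$ and with equality near $\NN$. Then $d\le|\mathsf N(K)|+Cd^2$, and $|\mathsf N(q)|\le\theta d+Cd^2$ by Lemma~\ref{lem:bulk}. Taylor expansion at $k_\eps*q=K-\eps^2k_\eps*H$ gives
\[
|\mathsf N(K)-k_\eps*\mathsf N(q)|\le C\eps^2\Big(\int k|\delta_zq|^2\,dz+k_\eps*|H|\Big).
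\]
Integrating over $\T$ we find $\|d\|_{L^1}\le\theta\|d\|_{L^1}+C\eps^2$. Since $|\LL_\eps Q|\le|H|+C\eps^{-2}d$, the first claim follows.

Write $\ell(\xi)=|\xi|^2\ell_0(\xi)$. As $k$ is radial, $\ell_0$ is smooth and positive, and all derivatives of $1/\ell_0$ grow at most polynomially. We have $\hat g_s(\xi)=s\,\mathsf m(s\xi)\widehat{\LL_\eps Q}(\xi)$ with
\[
\mathsf m(\xi)=i\xi\,\frac{\ell(2\xi)-\ell(\xi)}{|\xi|^2}\,\frac1{\ell_0(\eps\xi/s)}.
\]
For $\eps\le s$ these multipliers are bounded in the Schwartz space. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
It remains to prove thinness. Let $(s')^{0.96}\le\rho\le r\le1$. The case $\rho>r_0$ is trivial, so let $\rho\le r_0$. If $\Theta(x,\rho)\le\delta_0$ and $\bar s$ is small, Lemma~\ref{lem:small} gives $s|g_s(x)|\le Cs^{0.01}<\frac12s^\beta$ for all $s\in[\eps,s']$. Hence $\Theta(\cdot,\rho)>\delta_0$ on $\Sigma(s')$.

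Let $x_1,\dots,x_l$ be a maximal $\rho$-separated subset of $\Sigma(s')\cap B_r(y)$. Distinguishing $|x-y|\le2r$ and $|x-y|>2r$, we see that $\sum_iw((x-x_i)/\rho)\le Cw((x-y)/r)$. Therefore $l\delta_0\rho\le Cr\Theta(y,r)\le Cr$ by Lemma~\ref{lem:mono}.
\end{proof}

\section{Nonlocal to Local Limit}\label{sec:Limit}

We can now state the main result.

\begin{theorem}\label{thm:main}
Assume (A1)--(A2) and let $T>0$. For a sequence $\eps\to0$ let $(v_\eps,f_\eps)$ be weak solutions of \eqref{eq:DO1}--\eqref{eq:DO3}, and let $Q_\eps=Q[f_\eps]$. Suppose that
\[
v_\eps(0)\rightharpoonup v_0,\quad Q_\eps(0)\rightharpoonup Q_0\quad\text{in }L^2(\T),\qquad E_\eps(v_\eps(0),f_\eps(0))\to E_*<\infty.
\]
Then along a subsequence
\begin{alignat}{2}
v_\eps&\to v&\qquad&\text{in }L^2(\Omega_T)\text{ and weakly in }L^2(0,T;H^1(\T)),\label{eq:convv}\\
Q_\eps&\to Q&&\text{in }C([0,T];L^2(\T)),\label{eq:convQ}\\
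f_\eps&\to\pi_Q&&\text{in }L^\infty(0,T;L^1(\T\times\Sp)),\label{eq:convf}
\end{alignat}
where $(v,Q)$ is a weak solution of the Ericksen-Leslie system \eqref{eq:EL1}--\eqref{eq:EL3} with initial value $(v_0,Q_0)$. Moreover, $\sigma^L:D+h\cdot N\ge0$, and for all $t\in[0,T]$
\begin{equation}\label{eq:ELenergy}
\frac12\|v(t)\|_{L^2}^2+\alpha\E_0(Q(t))+\int_0^t\!\!\int_{\T}\big(\nu|\nabla v|^2+\sigma^L:D+h\cdot N\big)\,dx\,dt'\le E_*.
\end{equation}
\end{theorem}

\begin{remark}
Let $v_0\in L^2$ be solenoidal and let $Q_0\in H^1(\T;\NN)$ be arbitrary, so that point defects are allowed. Theorem~\ref{thm:existence} provides solutions with initial value $(v_0,\pi_{Q_0})$. Theorem~\ref{thm:main} applies to them with $E_*=\frac12\|v_0\|_{L^2}^2+\alpha\E_0(Q_0)$.
\end{remark}

\begin{remark}
The theorem identifies the elastic force as the integrable function $-(\nabla n)^Th$. Wherever $Q$ is locally in $L^2(0,T;H^2)$, this equals the divergence of the Ericksen stress up to a gradient. For general $H^1$-maps in three dimensions the two expressions can differ, as weakly harmonic maps which are not stationary show. We do not claim that they agree across singularities.
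\end{remark}

The proof requires solenoidal cut-offs for thin sets. They play the role of the correctors for perforated domains, cf.\ Allaire~\cite{Allaire}. The averaging argument in their construction resembles the one of Federer and Fleming~\cite{FF}.

\begin{lemma}\label{lem:cutoff}
For every $C_0$ there is some $C_1$ with the following property. Let $\Sigma$ be $(C_0,R_-)$-thin, $R_+\le1$, and $L:=\log(R_+/R_-)\ge C_1$. Then there is a smooth $U\colon\T\to\R^{3\times3}$ with solenoidal columns such that $U=I$ on $\Sigma$, $U=0$ outside the $R_+$-neighbourhood of $\Sigma$, and
\[
|I-U|\le1+\frac{C_1}L,\qquad|\nabla U|\le\frac{C_1}{R_-},\qquad\|\nabla U\|_{L^2}^2\le\frac{C_1}L.
\]
In the first inequality $|\cdot|$ is the operator norm.
\end{lemma}
\begin{proof}
Let $\lambda$ and $r$ be negative powers of $2$, where $\lambda$ is small depending only on $C_0$, and $R_-/\lambda\le r\le R_+/10$. We divide $\T$ into cubes of side $r$. For a cube $P$ let $F^-$ and $F^+$ be its left and right faces orthogonal to the unit vector $\mathbf e_1$, and let $F^0$ be the parallel square through its center.

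Call a segment in $P$ \emph{blocked} if it comes within distance $2\lambda r$ of $\Sigma$. The relevant part of $\Sigma$ is covered by $2C_0/\lambda$ balls of radius $\lambda r$. Choose $x\in F^+$ and $y\in F^0$ independently and uniformly. The intersection of $[x,y]$ with any intermediate parallel plane has a density of at most $4r^{-2}$, and the slope of $[x,y]$ is bounded. Hence $[x,y]$ is blocked with probability at most $C\lambda^2\cdot2C_0/\lambda\le\frac1{10}$. The same holds for $F^-$.

By Markov's inequality each face $F$ contains a point $x_F$ such that, in both adjacent cubes, $[x_F,y]$ is blocked with probability less than $\frac12$. So each cube has a point $y_P\in F^0$ for which neither $[x_{F^+},y_P]$ nor $[y_P,x_{F^-}]$ is blocked.

We regard an oriented segment as a vector measure with $\Div[a,b]=\delta_a-\delta_b$, where $\delta_a$ and $\delta_b$ are Dirac masses. Put $\mathsf c_F=\int_F[x,x_F]\,d\mathcal H^2(x)$. Then the measure
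\[
\mathbf 1_P\,\mathbf e_1+\mathsf c_{F^+}-\mathsf c_{F^-}+r^2\big([x_{F^+},y_P]+[y_P,x_{F^-}]\big)
\]
is solenoidal and has mass at most $Cr^3$. We sum it over all cubes with $\dist(P,\Sigma)<r$. The terms $\mathsf c_F$ cancel, except on faces at distance at least $r$ from $\Sigma$. Thus the sum equals $\mathbf e_1$ within distance $2\lambda r$ of $\Sigma$.

We mollify with radius $\lambda r$ and repeat the construction for $\mathbf e_2$ and $\mathbf e_3$. This gives a matrix field $U_r$ with solenoidal columns and $|U_r|+r|\nabla U_r|\le C$. It equals $I$ within distance $\lambda r$ of $\Sigma$ and vanishes beyond distance $4r$. By thinness its support has measure at most $Cr^2$, so that $\|\nabla U_r\|_{L^2}^2\le C$.

Finally, choose admissible radii $r_1,\dots,r_l$ with $r_{i+1}=\lambda r_i/4$ and $l\ge cL$, and let $U=\frac1l\sum_iU_{r_i}$. At each point all $U_{r_i}$, with at most one exception, are equal to $0$ or $I$. This gives the three estimates.
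\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We add an index $\eps$ to the quantities in \eqref{eq:notation} and Definition~\ref{def:DO}, except for $g_s$. Subsequences are not relabeled.

\emph{Step 1: Compactness.} By \eqref{eq:energy}, \eqref{eq:F}, Lemma~\ref{lem:bulk} and Pinsker's inequality, $v_\eps$ is bounded in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$, and uniformly in time
\[
\E_\eps(Q_\eps)\le C,\qquad\|\dist(Q_\eps,\NN)\|_{L^2}+\|f_\eps-\pi_{Q_\eps}\|_{L^1}\le C\eps.
\]
We have $Q_\eps-K_\eps=\eps\int k\,\delta_zQ_\eps\,dz$ and $\nabla K_\eps=-\int\nabla k\,\delta_zQ_\eps\,dz$. So Lemma~\ref{lem:nonlocal}(i) also gives $\|Q_\eps-K_\eps\|_{L^2}\le C\eps$ and $\int_{\T}e_\eps\,dx\le C$.

Let $b\in[0,1]$ be the mean of $\sqrt{f_\eps/\pi_{K_\eps}}$ under $\pi_{K_\eps}$. The mean of $(\sqrt{f_\eps/\pi_{K_\eps}}-1)^2$ equals $2(1-b)$, which is at most twice the variance $1-b^2$. Since $\pi_{K_\eps}$ is uniformly bounded from above and below, Poincar\'e's inequality shows that $\phi_\eps$ is bounded in $L^2(\Omega_T;H^1(\Sp))$. Moreover,
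\begin{equation}\label{eq:flux}
f_\eps-\pi_{K_\eps}=\tfrac{\eps^2}2\phi_\eps\big(\pi_{K_\eps}+\sqrt{f_\eps\pi_{K_\eps}}\big),\qquad\eps^{-2}f_\eps\nabla_m\mu_\eps=\sqrt{f_\eps\pi_{K_\eps}}\,\nabla_m\phi_\eps.
\end{equation}
Let $a_\eps(t)=\|v_\eps(t)\|_{H^1}^2+\|\phi_\eps(t)\|_{L^2(\T;H^1(\Sp))}^2$, which is bounded in $L^1(0,T)$. From \eqref{eq:flux} and the second moments of \eqref{eq:DO1} we obtain
\begin{equation}\label{eq:bounds}
\|H_\eps\|_{L^2}^2+\|\sigma_\eps\|_{L^2}^2+\|\partial_tQ_\eps+\partial_i(v_{\eps,i}Q_\eps)\|_{L^2}^2\le Ca_\eps(t).
\end{equation}
The force in \eqref{eq:DO3} can be written as
\[
\alpha\eps^{-2}Q_\eps:\nabla K_\eps=\Phi_\eps+\eps^{-2}\nabla\log Z(K_\eps),\qquad\Phi_\eps:=\alpha H_\eps:\nabla K_\eps,
\]
and $\Phi_\eps$ is bounded in $L^2(0,T;L^1)$. Hence $\partial_tv_\eps$ is bounded in $L^{4/3}(0,T;H^{-2})$. This gives \eqref{eq:convv} and convergence in $C_w([0,T];L^2)$.

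By \eqref{eq:bounds}, $\partial_tQ_\eps$ is bounded in $L^2(0,T;H^{-1})$. So a subsequence of $Q_\eps$ converges in $C([0,T];H^{-1})$. As in \cite{AT}, Lemma~\ref{lem:nonlocal}(ii) improves this to \eqref{eq:convQ}, and \eqref{eq:convf} follows. The limit $Q$ has values in $\NN$. It belongs to $L^\infty(0,T;H^1)$ by Lemma~\ref{lem:nonlocal}(iii), and $\partial_tQ+v\cdot\nabla Q\in L^2(\Omega_T)$ by \eqref{eq:bounds}. In particular $Q\in W^{1,3/2}(\Omega_T)$. We may assume that $\phi_\eps$, $H_\eps$, $\tau_\eps$, $\sigma_\eps$ converge weakly to $\phi$, $H$, $\tau$, $\sigma$.

\emph{Step 2: The Leslie stress and the director equation.} We have $\sqrt{f_\eps\pi_{K_\eps}}=\pi_{K_\eps}(1+\frac{\eps^2}2\phi_\eps)\to\pi_Q$ in $L^2(\Omega_T\times\Sp)$. So \eqref{eq:flux} lets us pass to the limit in \eqref{eq:DO1} and in the stress. With means taken under $\pi_Q$ we find
\begin{gather*}
(\partial_t+v\cdot\nabla)\pi_Q+\Div_m\big(\pi_Q(P_m(\nabla v)m-\nabla_m\phi)\big)=0,\\
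\tau=\langle\nabla_m\phi\otimes m\rangle,\qquad\sigma=\tau+\tfrac12\langle(m\cdot Dm)m\otimes m\rangle.
\end{gather*}
The chain rule and \eqref{eq:rot} give $(\partial_t+v\cdot\nabla)\pi_Q=-\Div_m(\pi_Q\zeta_a)$ with $a=\partial_tn+v\cdot\nabla n$. Hence for almost every $(t,x)$ the first equation reads
\[
\Div_m\big(\pi_Q(P_mDm-\zeta_N-\nabla_m\phi)\big)=0.
\]
Since $P_mDm=\frac12\nabla_m(m\cdot Dm)$, it follows that $\nabla_m\phi=P_mDm-\nabla_m\phi^N$. For symmetric $B'$ and antisymmetric $B$ we now get from \eqref{eq:rot}
\begin{align}
\tau:B'&=\langle Dm\cdot B'm\rangle-\langle(m\cdot Dm)(m\cdot B'm)\rangle-S\,N\cdot B'n,\label{eq:tausym}\\
\tau:B&=\langle\nabla_m\phi\cdot\zeta_{Bn}\rangle=(SDn-\gamma_1N)\cdot Bn=-h\cdot Bn,\label{eq:tauskew}
\end{align}
where $h$ is defined by \eqref{eq:EL2}. We insert $\langle m\otimes m\rangle=Sn\otimes n+\frac{1-S}3I$ and
\begin{multline*}
\langle(m\cdot Dm)m\otimes m\rangle=S_4(n\cdot Dn)n\otimes n+2\big(\tfrac1{15}-\tfrac2{21}S+\tfrac1{35}S_4\big)D\\
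+\tfrac{S-S_4}7\big(2Dn\otimes n+2n\otimes Dn+(n\cdot Dn)I\big).
\end{multline*}
This shows that $\sigma$ equals $\sigma^L$ up to a multiple of $I$. Furthermore,
\begin{equation}\label{eq:diss}
\tfrac12\langle(m\cdot Dm)^2\rangle+\langle|\nabla_m\phi|^2\rangle=\sigma:D-\langle\nabla_m\phi\cdot\zeta_N\rangle=\sigma^L:D+h\cdot N.
\end{equation}

To prove \eqref{eq:weakh} we use rotational invariance, as in \cite{Chen,LW2}. Let $B\in C_0^\infty(\Omega_T)^{3\times3}$ be antisymmetric and write $[B,u]=Bu-uB$. We have $\Div_m(Bm)=0$, $u:[B,u]=0$, and $\Lambda(u):[B,u]=0$, the last identity because $Z$ is invariant under rotations. Therefore
\begin{equation}\label{eq:torque}
\tau_\eps:B=-\alpha\eps^{-2}K_\eps:[B,Q_\eps]=\alpha\LL_\eps Q_\eps:[B,Q_\eps]=\alpha H_\eps:[B,K_\eps].
\end{equation}
Since $\delta_zQ_\eps:[B(x-\eps z),\delta_zQ_\eps]=0$, Lemma~\ref{lem:nonlocal} and \eqref{eq:convQ} yield
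\[
\int_{\Omega_T}\tau_\eps:B=\frac\alpha2\int_{\Omega_T}\!\int k(z)\,\delta_zQ_\eps:[\delta_zB,Q_\eps]\,dz\ \longrightarrow\ \alpha\int_{\Omega_T}A_{ij}\partial_iQ:[\partial_jB,Q].
\]
Here $\partial_iQ:[\partial_jB,Q]=2S^2\partial_in\cdot(\partial_jB)n$. Together with \eqref{eq:tauskew} this proves \eqref{eq:weakh}.

In the limit \eqref{eq:torque} also gives $\alpha H:[B,Q]=-h\cdot Bn$ almost everywhere, for all antisymmetric matrices $B$. Choosing $B=\partial_in\otimes n-n\otimes\partial_in$ pointwise, we obtain
\[
\alpha H:\nabla Q=-(\nabla n)^Th.
\]
Since $H_\eps\rightharpoonup H$, equation \eqref{eq:EL1} will follow once we have shown that
\begin{equation}\label{eq:goal}
\mathcal I_\eps:=\alpha\int_{\Omega_T}H_\eps:(\varphi\cdot\nabla)(K_\eps-Q)\to0
\end{equation}
for every solenoidal $\varphi\in C_0^\infty(\Omega_T)^3$.

\emph{Step 3: Modification of the test field.} Fix $\varphi$ and $M\ge1$. Let $\mathcal G_\eps$ be the set of times at which \eqref{eq:bounds} holds and at which both $a_\eps$ and its uncentered maximal function are at most $M$. Then
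\begin{equation}\label{eq:badtimes}
|(0,T)\setminus\mathcal G_\eps|\le C/M.
\end{equation}
Theorem~\ref{thm:thin} applies to $Q_\eps(t)$ for $t\in\mathcal G_\eps$. From now on $C$ is independent of $M$, whereas $C_M$ may depend on $M$. Neither depends on $\eps$ or on the number $s_0$ introduced below.

We have $sg_s=\Psi_s*Q_\eps$, where $\Psi_s=s^{-3}\Psi(\cdot/s)$ for a fixed Schwartz function $\Psi$. Thus \eqref{eq:bounds}, $|Q_\eps|\le1$ and the embedding $H^1\subset L^6$ give
\[
s\|\partial_tg_s\|_{L^\infty}\le C\big(\|\nabla\Psi_s\|_{L^{6/5}}+\|\Psi_s\|_{L^2}\big)a_\eps^{1/2}\le Cs^{-3/2}a_\eps^{1/2},
\]
where the norms are those of the periodized kernels. By the definition of $\mathcal G_\eps$ it follows that
\begin{equation}\label{eq:time}
s|g_s(t,x)-g_s(t',x)|\le C_Ms^{-3/2}|t-t'|\qquad\text{for }t,t'\in\mathcal G_\eps,\ x\in\T.
\end{equation}

Let $s_0$ be small depending on $M$, and let $\eps<s_0$. Put $s_{j+1}=s_j^{1.02}$ and define $l$ by $s_{l+1}<\eps\le s_l$. For $0\le j\le l$ we choose a smooth non-negative partition of unity $(\vartheta_{j,i})_i$ in time. We require that its supports are intervals of length at most $2s_j^{1.55}$, that at most two of them overlap, and that $|\vartheta_{j,i}'|\le Cs_j^{-1.55}$.

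If $\operatorname{supp}\vartheta_{j,i}$ meets $\mathcal G_\eps$, we pick a time $t_{j,i}$ in the intersection. We let $\Sigma_{j,i}$ be the set $\Sigma(s_j)$ of Theorem~\ref{thm:thin} for $Q_\eps(t_{j,i})$. We let $U_{j,i}$ be the field of Lemma~\ref{lem:cutoff} for this set, with $R_-=s_j^{0.96}$ and $R_+=s_j^{0.95}$. Otherwise we put $U_{j,i}=0$. Now we define
\[
U_j=\sum_i\vartheta_{j,i}U_{j,i},\qquad\varphi_{-1}=\varphi,\qquad\varphi_j=(I-U_j)\varphi_{j-1},\qquad\psi=\varphi-\varphi_l.
\]

We claim that
\begin{equation}\label{eq:vanish}
t\in\mathcal G_\eps,\quad\eps\le s\le s_0,\quad|g_s(t,x)|\ge s^{\beta-1}\qquad\Longrightarrow\qquad\varphi_l(t,x)=0.
\end{equation}
Indeed, let $s_{j+1}<s\le s_j$ and $\vartheta_{j,i}(t)\ne0$. Then $t_{j,i}$ is defined, and $|t-t_{j,i}|\le2s_j^{1.55}\le2s^{1.51}$. By \eqref{eq:time},
\[
s|g_s(t_{j,i},x)|\ge s^\beta-C_Ms^{0.01}\ge\tfrac12s^\beta.
\]
So $x\in\Sigma_{j,i}$ for all these $i$. Hence $U_j(t,x)=I$, which proves \eqref{eq:vanish}.

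Next we estimate $\psi$. The logarithms in Lemma~\ref{lem:cutoff} are
\[
L_j=0.01\cdot1.02^j\log(1/s_0).
\]
They grow geometrically. Hence $\prod_j(1+C_1/L_j)\le2$ for small $s_0$, and
\begin{equation}\label{eq:sup}
|\varphi_j|\le2\|\varphi\|_{L^\infty}\qquad\text{for all }j.
\end{equation}
At each time the supports of $U_j$ and $\partial_tU_j$ have measure at most $C_Ms_j^{1.9}$. The product rule therefore gives, uniformly in $t$,
\begin{gather*}
|\operatorname{supp}\psi(t)|\le C_M\sum_js_j^{1.9},\qquad\|\nabla\psi(t)\|_{L^2}\le C_M\sum_jL_j^{-1/2},\\
\|\partial_t\psi(t)\|_{L^{6/5}}\le C_M\sum_js_j^{1.9\cdot\frac56-1.55}=C_M\sum_js_j^{1/30}.
\end{gather*}

Since $\psi=\sum_jU_j\varphi_{j-1}$ and the columns of $U_j$ are solenoidal, we have
\[
|\Div\psi|\le C\sum_j|U_j||\nabla\varphi_{j-1}|,\qquad|\nabla\varphi_{j-1}|\le C_Ms_{j-1}^{-0.96}\quad\text{for }j\ge1.
\]
The kernel of $\nabla\Delta^{-1}$ on $\T$ is bounded by $C|x|^{-2}$. By thinness, the $R_+$-neighbourhood of $\Sigma_{j,i}$ meets a ball of radius $r\ge R_+$ in a set of measure at most $C_MR_+^2r$. Summing over dyadic annuli, we see that the integral of $|x-\cdot|^{-2}$ over this neighbourhood is at most $C_MR_+$, for every $x$. As $s_j^{0.95}=s_{j-1}^{0.969}$, we obtain
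\[
\|\psi-\mathbb P\psi\|_{L^\infty}=\|\nabla\Delta^{-1}\Div\psi\|_{L^\infty}\le C_M\sum_js_j^{0.009}.
\]
All these series converge when extended over $j\ge0$, and they tend to zero with $s_0$. Writing $o(1)$ for quantities which tend to zero as $s_0\to0$ for fixed $M$, uniformly in $\eps$, we have shown
\begin{equation}\label{eq:psi}
\sup_t\Big(|\operatorname{supp}\psi(t)|+\|\nabla\psi\|_{L^2}+\|\partial_t\psi\|_{L^{6/5}}+\|\psi-\mathbb P\psi\|_{L^\infty}\Big)=o(1).
\end{equation}

\emph{Step 4: Convergence of the force.} We split
\[
\mathcal I_\eps=\int_{\Omega_T}\Phi_\eps\cdot\psi-\alpha\int_{\Omega_T}H_\eps:(\psi\cdot\nabla)Q+\alpha\int_{\Omega_T}H_\eps:(\varphi_l\cdot\nabla)(K_\eps-Q).
\]
For the first term we test \eqref{eq:DO3} with the smooth field $\mathbb P\psi$. This gives
\[
\int_{\Omega_T}\Phi_\eps\cdot\psi=\int_{\Omega_T}\Big(\Phi_\eps\cdot(\psi-\mathbb P\psi)-v_\eps\cdot\partial_t\psi+(\nu\nabla v_\eps+\sigma_\eps-v_\eps\otimes v_\eps):\nabla\mathbb P\psi\Big).
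\]
Here $\Phi_\eps$ is bounded in $L^1(\Omega_T)$, $v_\eps$ in $L^1(0,T;L^6)$, and $\nu\nabla v_\eps+\sigma_\eps-v_\eps\otimes v_\eps$ in $L^1(0,T;L^2)$. So the first term is $o(1)$ by \eqref{eq:psi}. The second term is $o(1)$ by \eqref{eq:sup}, \eqref{eq:psi} and the absolute continuity of $\int|\nabla Q|^2$.

In the third term, $\nabla(K_\eps-Q)$ is bounded in $L^\infty(0,T;L^2)$. By \eqref{eq:badtimes} and \eqref{eq:sup}, the times outside $\mathcal G_\eps$ therefore contribute at most $CM^{-1/2}$. For $t\in\mathcal G_\eps$ let $s_*$ be the number of the form $2^i\eps$ in $(s_0,2s_0]$. Then
\[
\nabla K_\eps=\nabla k_{s_*}*Q_\eps+\sum_{s=2^i\eps,\ \eps\le s\le s_0}g_s.
\]
By \eqref{eq:vanish} and Theorem~\ref{thm:thin},
\[
\int_{\T}|\varphi_l|^2|g_s|^2\,dx\le Cs^{\beta-1}\|g_s\|_{L^1}\le C_Ms^\beta.
\]
Summing the square roots over the dyadic scales, we find for $t\in\mathcal G_\eps$
\[
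\|(\varphi_l\cdot\nabla)(K_\eps-Q)\|_{L^2}\le C_Ms_0^{\beta/2}+C\|k_{s_*}*\nabla Q-\nabla Q\|_{L^2}+Cs_0^{-1}\|Q_\eps-Q\|_{L^2}.
\]
The first two terms on the right are $o(1)$ in $L^2(0,T)$. The last one tends to zero as $\eps\to0$, by \eqref{eq:convQ}. Altogether,
\[
\limsup_{\eps\to0}|\mathcal I_\eps|\le CM^{-1/2}+o(1).
\]
Letting first $s_0\to0$ and then $M\to\infty$ proves \eqref{eq:goal}.

Hence $(v,Q)$ is a weak solution in the sense of Definition~\ref{def:EL}. It attains the initial values because $v_\eps$ and $Q_\eps$ converge in $C_w([0,T];L^2)$. Finally, \eqref{eq:ELenergy} follows from \eqref{eq:energy} by weak lower semicontinuity, Lemma~\ref{lem:nonlocal}(iii) and \eqref{eq:diss}.
\end{proof}

\end{document}
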